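\documentclass[oneside,a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\var}{Var}
\def\PP{\mathbb P}
\def\EE{\mathbb E}
\def\RR{\mathbb R}
\def\LL{\mathcal L}
\def\GG{\mathcal G}

\title{Energy exchanges and Fourier's law for colliding Lorentz processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Sinai billiard, Lorentz process, hard disks, rare interaction limit, heat equation}

\begin{document}

\begin{abstract}
Small hard disks move among periodic convex obstacles with finite horizon and collide elastically with each other. We prove that, as their diameter $r$ goes to $0$, their speeds follow the Markov jump process of Gaspard and Gilbert. The error is a power of $r$, even when the number of disks and the number of collisions grow like a small power of $1/r$. From this we derive the nonlinear heat equation, with conductivity proportional to the square root of the temperature, for a deterministic system of hard balls arranged in layers.
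\end{abstract}
\maketitle

\section*{Introduction}
A {\bf Lorentz process} is the motion of one particle which bounces on fixed obstacles. Here the obstacles are the $\mathbb Z^2$-translates of finitely many bounded convex open subsets of $\RR^2$. Their boundaries are $C^3$ with positive curvature, and their closures do not meet. The {\bf horizon is finite}: each line enters some obstacle. We write $Q$ for the complement of the obstacles in the torus $\RR^2/\mathbb Z^2$ and $|Q|$ for its area. The motion of one particle in $Q$ is ergodic \cite{Sinai} and exponentially mixing \cite{BDL}, and its lift to the plane is diffusive \cite{BS}.

P\`ene \cite{Pene} obtained the expectation, the variance and the almost sure growth of the number of self-intersections of the lifted trajectory (see also \cite{Ph}). Such crossings have no effect on the motion, and the speed never changes. To describe the transport of heat, one needs several trajectories, and their encounters have to be real collisions.

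We therefore put $N$ particles of unit mass in $Q$, with positions $q=(q_a)$ and velocities $v=(v_a)$. Let $r>0$, and let $(\lambda_{ab})$ be a symmetric array with values in $[0,1]$. If $\lambda_{ab}>0$, particles $a$ and $b$ {\bf collide} when $q_b-q_a=r\lambda_{ab}\,\omega$ with $|\omega|=1$. Their velocities then become
\begin{equation}\label{rule}
v_a'=v_a-\langle v_a-v_b,\omega\rangle\omega,\qquad
v_b'=v_b+\langle v_a-v_b,\omega\rangle\omega .
\end{equation}
If $\lambda_{ab}=0$ they ignore each other. The case $\lambda_{ab}\equiv1$ is a gas of hard disks of diameter $r$, with $Q$ the domain available to the centres. Only the initial state is random. The object of this paper is the {\bf vector of speeds} $s(t)=(|v_a(t)|)_{a\le N}$.

Gaspard and Gilbert \cite{GG} proposed to obtain Fourier's law from a billiard in two steps. The first step is to show that, when collisions are rare, the speeds form a Markov process $(S_t)$. With our normalization, its generator is
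\begin{equation}\label{gen}
\LL\psi(s)=\sum_{a<b}\frac{\lambda_{ab}}{|Q|}\int
\langle v_a-v_b,\omega\rangle_+\,\big(\psi(s')-\psi(s)\big)\,
d\omega\,\frac{d\theta_a\,d\theta_b}{(2\pi)^2}.
\end{equation}
Here $v_a=s_ae^{i\theta_a}$, $v_b=s_be^{i\theta_b}$, $d\omega$ is arc length on the unit circle, and $s'$ is the vector of speeds after \eqref{rule}. For $\lambda_{ab}\equiv1$ this is the model of Kac \cite{Kac} with refreshed directions. The second step is a hydrodynamic limit for this process.

Spectral gaps for such processes were obtained by Grigo, Khanin and Sz\'asz \cite{GKS} and by Sasada \cite{Sasada}. Towards the first step, the expected limit was computed for a ball and a piston in \cite{BGNST}, and an equidistribution theorem was proved in \cite{BNST}; see the survey \cite{BGST}. To our knowledge, the first step has not been proved for any system of hard disks. Poisson laws for visits to small sets, as in \cite{PS}, are not sufficient, since each visit changes the dynamics. The closest theorem is that of Dolgopyat and Liverani \cite{DL}, who obtained a diffusion for the energies of a fixed number of geodesic flows with a weak smooth coupling.

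Let $\nu_s$ be the law under which the speeds equal $s$, while the positions (in $Q$) and the directions are independent and uniform. For $K\ge2$, we say that a system with initial law $\PP$ satisfies $(H_K)$ if:
\begin{itemize}
\item $2\le N\le K$, and every nonzero $\lambda_{ab}$ is at least $1/K$;
\item $\PP$ has a density which is $e^K$-Lipschitz in $v$ and vanishes for $|v|\ge K$;
\item $\PP\le K\int\nu_s\,\varpi(ds)$ for a probability $\varpi$ on $[0,K]^N$ whose two-dimensional marginals have densities bounded by $K$.
\end{itemize}

\begin{thm}\label{main}
There exist $\kappa,r_0>0$, depending only on $Q$, with the following property. Let $r<r_0$ and $K=r^{-\kappa}$, and assume $(H_K)$. Let $S$ have generator $\LL$, with $S_0$ distributed as $s(0)$. Then
$$\big|\EE[\varphi(s(t_1/r),\dots,s(t_p/r))]-\EE[\varphi(S_{t_1},\dots,S_{t_p})]\big|\le r^{\kappa}$$
for all $p\le K$, all $t_1,\dots,t_p\in[0,K]$, and all $\varphi$ bounded by $1$ and $1$-Lipschitz for the maximum of the $p$ Euclidean norms.
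\end{thm}

\begin{coro}\label{fixed}
Fix $N\ge2$, $(\lambda_{ab})$ and an absolutely continuous law on $Q^N\times\RR^{2N}$. Start from this law, conditioned on the absence of overlaps. As $r\to0$, the finite-dimensional distributions of $(s(t/r))_{t\ge0}$ converge to those of $S$.
\end{coro}

The uniformity in Theorem \ref{main} lets us carry out both steps for the following {\bf layered gas}. Balls of diameter $r$ have their centres constrained to $M$ horizontal planes with spacing $r\sqrt{1-\lambda^2}$, where $\lambda$ is small. Each plane carries $n$ balls. The obstacles are vertical columns, and the boundary conditions are periodic. Thus the layers are indexed by $\mathbb Z/M\mathbb Z$, and $\lambda_{ab}$ equals $1$ within a layer, $\lambda$ between adjacent layers, and $0$ otherwise. The temperature of layer $i$ is $E_i=\frac1{2n}\sum_{a\in i}s_a^2$.

\begin{thm}\label{fourier}
Let $\Theta_0$ be smooth and positive on $\RR/\mathbb Z$, and let $\Theta$ solve
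\begin{equation}\label{heat}
\partial_t\Theta=\frac{2\sqrt\pi}{|Q|}\,\partial_x\big(\sqrt\Theta\,\partial_x\Theta\big),
\qquad\Theta(0,\cdot)=\Theta_0 .
\end{equation}
Start the layered gas from uniform non-overlapping positions and independent centred Gaussian velocities, with covariance $\Theta_0(i/M)\,\mathrm{Id}$ in layer $i$. Let $M\to\infty$ with $n\ge M^{15}$, $0<\lambda\le n^{-10}$ and $0<r\le\lambda^{2/\kappa}$. Then, for every $t>0$,
$$\max_i\Big|E_i\Big(\frac{M^2t}{n\lambda r}\Big)-\Theta(t,i/M)\Big|\longrightarrow0
\quad\mbox{in probability.}$$
\end{thm}

This is a single limit, in which all parameters may be powers of $M$, and the variations of the temperature are of order one. In comparison, the heat equation of \cite{CLO} comes from a deterministic dynamics with an external chaotic forcing. The Fourier equations obtained for hard spheres through the Boltzmann equation in \cite{BGS,DHM} describe small variations of the temperature.

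Two limitations should be stated. The original model of \cite{GG} confines the disks in cells with corners; we obtain the same Markov process but do not treat that geometry. Also, Theorem \ref{fourier} uses many particles per layer and a weak coupling between layers. It does not settle the hydrodynamic limit with one particle per site.

The main difficulty is that the $N$-particle system is a semi-dispersing billiard of high dimension, for which the tools of the planar theory are not available. We prove no hyperbolicity for it. We show that convexity alone lets one insert very small jumps in an orbit while hardly changing its law. After a random jump the particles are conditionally independent, and the mixing of \emph{one} particle erases everything but the speeds. Shadowing goes back to Anosov and Bowen, and Kifer \cite{Kifer} used it for random perturbations of hyperbolic systems. The positivity we use is the classical one for semi-dispersing billiards \cite{SC}.

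Section \ref{billiard} presents the billiard systems and the limit process. Section \ref{shadow} contains the shadowing result. Recollisions are estimated in Section \ref{reco}. Theorem \ref{main} and Corollary \ref{fixed} are proved in Section \ref{proofmain}, and Theorem \ref{fourier} in Section \ref{proofheat}.

\section{Lorentz processes and billiard systems}\label{billiard}
Norms are Euclidean. The letters $C,c$ denote positive constants which may change from line to line. Until the end of Section \ref{proofmain} they depend only on $Q$. The exponent $\kappa$ is chosen last, and $r$ is then taken small enough.

\subsection{One particle}
We write $\gamma_{p,\theta}(u)$ for the position after length $u$ of a single particle leaving $p\in Q$ in direction $\theta$. The lengths of complete flights lie in an interval $[\tau_{\min},\tau_{\max}]\subset(0,\infty)$. Let $\phi^t$ be the flow at unit speed and $\mu$ the uniform probability on $Q\times S^1$. Baladi, Demers and Liverani \cite{BDL} proved that $\phi^t$ mixes exponentially. We only need the following case: if $f,g$ are smooth and compactly supported in the interior of $Q\times S^1$, then
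\begin{equation}\label{BDL}
\Big|\int f\cdot g\circ\phi^t\,d\mu-\int f\,d\mu\int g\,d\mu\Big|
\le C\|f\|_{C^2}\|g\|_{C^2}\,e^{-ct}\qquad(t\ge0).
\end{equation}

\subsection{Several particles}
Put $\rho_{ab}=r\lambda_{ab}$. We call {\bf walls} the functions $\dist(q_a,\partial Q)$ and, when $\rho_{ab}>0$, the functions $\dist(q_a,q_b)-\rho_{ab}$. The system is the billiard in the part of $Q^N$ where all walls are nonnegative. Its flow $\Phi^t$ is defined almost everywhere and preserves $\vol=dq\,dv$. An {\bf impact} is either a reflection on an obstacle or a collision between two particles. In the {\bf free flow}, particles are reflected by the obstacles but pass through each other. The free flow preserves every $\nu_s$.

Consider a transversal impact on one wall, with incoming velocity $v$ and unit normal $\mathbf n$. Let $R$ be the orthogonal reflection in $\mathbf n^\perp$. Differentiating the reflection law shows that a variation $(\xi,\zeta)$ of $(q,v)$ is transformed into
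\begin{equation}\label{jacobi}
\big(R\xi,\,R(\zeta+W\xi)\big),\qquad
\langle W\xi,\xi\rangle=2|\langle v,\mathbf n\rangle|\;
\mathrm{II}\Big(\xi-\frac{\langle\xi,\mathbf n\rangle}{\langle v,\mathbf n\rangle}v\Big).
\end{equation}
Here $W$ is symmetric and $\mathrm{II}$ is the second fundamental form. Each wall bounds a convex cylinder, so $W\ge0$.

\subsection{The limit process}
The process $S$ preserves $|s|$. The map \eqref{rule} is an isometric involution which changes the sign of $\langle v_a-v_b,\omega\rangle$. Hence $S$ is reversible for every law under which the energies $s_a^2/2$ are i.i.d.\ exponential. If the angles are measured from $\omega$, then
\begin{equation}\label{newspeed}
(s_a')^2=s_a^2\sin^2\theta_a+s_b^2\cos^2\theta_b,\qquad
v_a'\times v_b'=\tfrac12\big(s_b^2\sin2\theta_b-s_a^2\sin2\theta_a\big).
\end{equation}

\begin{lem}\label{lip}
Copies $S,\tilde S$ started at $s,\tilde s$ can be coupled so that $|S_u-\tilde S_u|\le|s-\tilde s|$ for all $u\le t$, outside an event of probability at most $CN^2t|s-\tilde s|$.
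\end{lem}
\begin{proof}
Let both copies jump with the same $(a,b,\theta_a,\theta_b,\omega)$ at the smaller of their two rates. A common jump does not increase their distance, because \eqref{rule} is a linear isometry. Until the first separate jump, the rate of separate jumps is at most $CN^2|s-\tilde s|$.
\end{proof}

\section{A shadowing result}\label{shadow}
In this section $N\ge1$. Let $V\ge1$ and $T>0$, and let $w$ be smaller than a constant depending on $Q$. We assume that $N$, $V$, $T$ and the inverses of the nonzero $\rho_{ab}$ are at most $w^{-1/10}$. We set $h=1/\lceil10V/w\rceil$ and suppose that $T=mh$ with $m$ an integer.

A state $(q,v)$ is {\bf regular} if all walls are at least $w^2$, if at most one wall $d$ is less than $w$, and if this wall satisfies $|\langle v,\nabla d\rangle|\ge\sqrt w$. Let $\GG_T$ be the set of states with $|v|\le V$ whose orbit is regular at the times $0,h,\dots,mh$.

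The positions for which one given wall is less than $u$ have volume $O(u)$. For two given walls the volume is $O(u^2)$, as one sees by integrating first over a particle which appears in only one of them. So the irregular states with $|v|\le V$ have volume at most $CN^4(2V)^{2N}w^{3/2}$. By invariance of the volume,
\begin{equation}\label{good}
\vol\big(\{|v|\le V\}\setminus\GG_T\big)\le C(T+1)VN^4(2V)^{2N}\sqrt w .
\end{equation}

Given $z=(z_1,\dots,z_m)$ in $(\RR^{4N})^m$, the {\bf kicked orbit} of $x_0$ is defined by $x_k=\Phi^h(x_{k-1})+z_k$.

\begin{prop}\label{propshadow}
There is a constant $C_0\ge4$ such that the following holds with $\delta=w^{C_0}$. Let $|z_k|\le\delta$ for all $k$, and let $z'\in\RR^{2N}$ with $|z'|\le\delta$. There is an injective map $\Psi$ on $\GG_T$, locally the restriction of a $C^1$ map, such that for every $y\in\GG_T$:
\begin{itemize}
\item[(a)] the kicked orbit $(x_k)$ of $x_0=\Psi(y)$ has in each step the same impacts as the orbit of $y$, and $|x_k-\Phi^{kh}y|\le w^3$ for $k\le m$;
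\item[(b)] $q(x_0)=q(y)$ and $q(x_m)=q(\Phi^Ty)+z'$;
\item[(c)] $\big||\det D\Psi(y)|-1\big|\le w$.
\end{itemize}
\end{prop}
\begin{proof}
Put $y_k=\Phi^{kh}y$ and $Y=(y_0,\dots,y_m)$. The exponents $C$ below do not depend on $C_0$.

\underline{One step}. During a step, the walls vary by less than $w/5$. So only a wall $d$ which is initially less than $w$ can be reached. In straight motion, $\langle v,\nabla d\rangle$ varies by at most $CV^2w^{-1/10}h\le Cw^{4/5}$, which is much smaller than $\sqrt w$. There are thus two cases. Either $d$ is monotone and stays above $w^2$, or there is exactly one impact. In the second case $|\langle v,\nabla d\rangle|\ge\sqrt w/2$ at the impact, which is separated from both ends of the step by a time at least $w^2/(2V)$.

The walls are $C^3$ near their zero sets. By the implicit function theorem, $\Phi^h$ is $C^2$ on the ball of radius $w^C$ around $y_{k-1}$, with the same impact, and its first two derivatives are bounded by $w^{-C}$. Also $\|W\|\le w^{-C}$ in \eqref{jacobi}. Consequently the map
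$$H(x_0,\dots,x_m)=\Big(q(x_0),\ \big(x_k-\Phi^h(x_{k-1})\big)_{1\le k\le m},\ q(x_m)\Big)$$
is $C^2$ on a ball of radius $w^C$ around $Y$, and $\|D^2H\|\le w^{-C}$ there. Its source and its target have the same dimension $4N(m+1)\le w^{-C}$.

\underline{The linear problem}. We claim that
\begin{equation}\label{inverse}
\|DH(Y)^{-1}\|\le w^{-C}.
\end{equation}
Take a tangent vector whose image under $DH(Y)$ has norm at most $1$. Transport its components along the steps, and undo the successive reflections $R$. The variation of the position becomes a piecewise affine function $J:[0,T]\to\RR^{2N}$, and its slope $J'$ is the variation of the velocity. We have $|J(0)|,|J(T)|\le1$. At the times $kh$, both $J$ and $J'$ have jumps of size at most $1$. At an impact, $J$ is continuous and $J'$ jumps by $WJ$, where $W$ now denotes an orthogonal conjugate of the matrix in \eqref{jacobi}.

Write $J=J_0+J_1$, where $J_1$ is a step function plus an affine function, with the same jumps and boundary values as $J$. Then $|J_1|\le Cm$. The function $J_0$ is continuous and vanishes at $0$ and $T$, and $J_0'$ has the same jumps as $J'$. Integrating by parts and using $W\ge0$, we get
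$$\int_0^T|J_0'|^2\le-\sum_{\rm impacts}\langle J_0,W(J_0+J_1)\rangle+m\sup|J_0|
\le w^{-C}\sup|J_0| .$$
Since $\sup|J_0|^2\le T\int_0^T|J_0'|^2$, this gives $\sup|J|\le w^{-C}$. Hence $J'$ has total variation at most $w^{-C}$. Its integral over $[0,T]$ is $O(m)$ and $T\ge h$, so $\sup|J'|\le w^{-C}$ as well. This proves \eqref{inverse}.

\underline{Construction of $\Psi$}. By \eqref{inverse} and the inverse function theorem, $H$ is injective on a ball $\mathcal B$ of radius $w^C$ around $Y$. Its inverse is $w^{-C}$-Lipschitz, and is defined on a ball around $H(Y)$ whose radius is again a fixed power of $w$. For $C_0$ large, we may therefore define $X=(x_0,\dots,x_m)\in\mathcal B$ by
$$H(X)=H(Y)+(0,z,z').$$
Then $|X-Y|\le w^{-C}\delta$, and $\Psi(y)=x_0$ satisfies (a) and (b). Local uniqueness shows that $\Psi$ agrees near $y$ with a $C^1$ map.

Suppose that $\Psi(\tilde y)=\Psi(y)$. The kicked orbit $X$ is then the same for both points. So the orbit $\tilde Y$ of $\tilde y$ belongs to $\mathcal B$ and $H(\tilde Y)=H(Y)$. Hence $\tilde y=y$.

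\underline{The Jacobian}. Let $B_z(x_0)=(q(x_0),q(x_m))$, computed along the kicked orbit. The change of variables $(x_0,\dots,x_m)\mapsto(x_0,z_1,\dots,z_m)$ is triangular with Jacobian $1$. It follows that $|\det DB_z(x_0)|=|\det DH(X)|$, an identity in the spirit of Hill's formula. Since $B_z\circ\Psi=B_0+(0,z')$,
$$|\det D\Psi(y)|=|\det DH(Y)|\,/\,|\det DH(X)| .$$
The matrix $DH(Y)^{-1}DH(X)$ is within $w^{-C}\delta$ of the identity, and its dimension is at most $w^{-C}$. Its determinant is thus $1+O(w^{-C}\delta)$. This gives (c) for $C_0$ large.
\end{proof}

We use this proposition twice, with very different values of $w$.

\begin{coro}\label{coupling}
Assume $(H_K)$ with $K=r^{-\kappa}$, and take $V=K$, $w=e^{-K^2}$, $T\le3K/r$. Consider kicks of norm at most $\delta$, possibly random but independent of the initial state. The orbit and the kicked orbit, each with initial law $\PP$, can be coupled so that, with probability at least $1-e^{-K}$, the first starts in $\GG_T$ and the two are related as in {\rm(a)}.
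\end{coro}
\begin{proof}
Condition on the kicks and take $z'=0$. Let $f\le Ke^K$ be the density of $\PP$. Consider the image under $y\mapsto(y,\Psi(y))$ of the measure
$$\mathbf 1_{\GG_T}(y)\min\big(f(y),\,f(\Psi(y))|\det D\Psi(y)|\big)\,dy .$$
As $\Psi$ is injective, both marginals are bounded by $\PP$. Recall that $\Psi$ preserves $q$ and that $f$ is Lipschitz in $v$. By \eqref{good}, (a) and (c), the missing mass is at most $r^{-1}K^{CK}\sqrt w\le e^{-K}$. We complete this measure to a coupling.
\end{proof}

\begin{coro}\label{spread}
Let $N=1$ and $V=2$. For every measurable family $(A_p)_{p\in Q}$ of subsets of the torus,
$$\vol\{y\in\GG_T:\ q(\Phi^Ty)\in A_{q(y)}\}\le C\delta^{-2}\sup_p|A_p| .$$
\end{coro}
\begin{proof}
Take $z=0$. By (b) and (c), the left side is at most
$2\vol\{x:\ |v|\le3,\ q(\Phi^Tx)-z'\in A_{q(x)}\}$. Average this bound over $|z'|\le\delta$.
\end{proof}

\section{Estimate of the recollisions}\label{reco}
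Two trajectories issued from one point may cross many times. We first show that they rarely reach a crossing together. For an integer $L\ge2$, for $\varepsilon\in(0,1)$ and for a ratio of speeds $\varrho\in[0,L]$, let
$$Z_\varepsilon(\varrho)=\big\{(p,\theta,\theta'):\ \dist(\gamma_{p,\theta}(\varrho u),\gamma_{p,\theta'}(u))\le\varepsilon
\mbox{ for some }u\in[1/L,L]\big\}.$$

\begin{lem}\label{cross}
There are $c_1,C_1>0$ such that $\int_0^L|Z_\varepsilon(\varrho)|\,d\varrho\le CL^{C_1}\varepsilon^{c_1}$.
\end{lem}
\begin{proof}
Use Section \ref{shadow} with $N=1$, $V=2$ and $w=\varepsilon^{1/(4C_0+3)}$. We may assume that $w$ is small and that $L\le w^{-1/10}$, since otherwise the bound is trivial for suitable constants.

Say that $(p,\theta,\theta')$ is tangential if a flight of $\gamma_{p,\theta}[0,L^2]$ and a flight of $\gamma_{p,\theta'}[0,L]$ come within $\varepsilon$ of each other and make an angle less than $\sqrt\varepsilon$ modulo $\pi$. Fix $\theta$. Prolong each flight of $\gamma_{p,\theta}[0,L^2]$ by $\tau_{\max}$ at both ends, and let $A_p$ be the $C\sqrt\varepsilon$-neighbourhood of these segments. Then $|A_p|\le CL^2\sqrt\varepsilon$.

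For a tangential triple, the second flight lies entirely in $A_p$. If $\dist(p,\partial Q)>2h$, a particle leaving $p$ in direction $\theta'$ with any speed in $[1,2]$ is therefore in $A_p$ at one of the times $h,2h,\dots,L$. By \eqref{good} and Corollary \ref{spread}, tangential triples have measure at most
$$CL\sqrt w+C(L/h)\,\delta^{-2}L^2\sqrt\varepsilon\le CL^3\sqrt w .$$

For any other triple, consider the pairs $(u_1,u_2)\in[0,L^2]\times[1/L,L]$ such that $\gamma_{p,\theta}(u_1)$ is within $\varepsilon$ of $\gamma_{p,\theta'}(u_2)$. They are covered by $CL^3$ sets of diameter $C\sqrt\varepsilon$. The ratios $u_1/u_2\le L$ which they produce have measure at most $CL^5\sqrt\varepsilon$. Fubini's theorem ends the proof.
\end{proof}

From now on $K=r^{-\kappa}$, $N\le K$, and
$$\sigma=K^{-10},\quad\ell=\lceil K^{13}\rceil,\quad D=\lceil K^{25}\rceil,\quad
\Delta=D-\ell,\quad\vartheta=rDK^{-8}.$$
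We take $\varepsilon=\sqrt r$, $L=\lceil r^{-c_2}\rceil$ and $\eta=L^{-1/3}$. The constant $c_2\in(0,1/10)$ is fixed so that $L^{C_1+1}=o(\varepsilon^{-c_1/4})$. Then $\kappa$ is taken so small that the fixed powers of $K$ met below are negligible compared with $\eta^{-1/10}$.

Define the set of exceptional ratios by
$$\mathcal E=\{\varrho\in[0,L-1]:\ |Z_\varepsilon(\varrho)|>\varepsilon^{c_1/2}\},$$
and let $\mathcal E^+$ be its $4r^2$-neighbourhood in $[0,L]$. If $|\varrho-\varrho'|\le4r^2$, then $Z_\varepsilon(\varrho)\subset Z_{2\varepsilon}(\varrho')$. So Lemma \ref{cross} gives
\begin{equation}\label{exc}
|\mathcal E^+|\le\varepsilon^{c_1/4}.
\end{equation}

Let $\beta(s)$ be the minimum of all the terms $s_a-\sigma$ and $\dist(s_a/s_b,\mathcal E)$, $a\ne b$. We call $s$ {\bf admissible} if $|s|\le2K$ and $\beta(s)>0$. A collision is {\bf critical} if, just after it, one of these terms involving a colliding particle is at most $3r^2$. Under $\nu_s$, states with an overlap are left motionless by convention.

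\begin{prop}\label{block}
Let the interacting system start from $\nu_s$.
\begin{itemize}
\item[(i)] If $s\in[0,2K]^N$, a collision occurs before time $t$ with probability at most $CK^3rt$.
\item[(ii)] If $s$ is admissible, each of the following events has probability $O(\vartheta)$: at least two collisions in $[0,D]$; a collision in $[\Delta,D]$; a critical collision in $[0,D]$.
\item[(iii)] If $s$ is admissible and $|\psi|\le1$, then
$\EE_{\nu_s}[\psi(s(\Delta))]=e^{rD\LL}\psi(s)+O(\vartheta)$.
\end{itemize}
\end{prop}
\begin{proof}
An encounter of $a$ and $b$ is an instant at which their distance decreases through $\rho_{ab}$ under the free flow. As for the crossings in \cite{Pene}, we count encounters by the flux of the invariant measure through a virtual obstacle. Their intensity is
\begin{equation}\label{flux}
\frac{r\lambda_{ab}}{|Q|^2}\,\langle v_a-v_b,\omega\rangle_+\,
\mathbf 1_{\{q_a,\,q_a+\rho_{ab}\omega\in Q\}}\;dt\,dq_a\,d\omega\,\frac{d\theta_a\,d\theta_b}{(2\pi)^2},
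\end{equation}
and the other particles are independent and uniform. The first collision is an encounter, which proves (i).

From an encounter, follow the free flow backward for a time $D$. Also apply \eqref{rule} and follow the free flow forward for a time $D$. The encounter is isolated if no other contact or overlap occurs in these two motions. We claim that non-isolated encounters form a proportion $O(r^c)$, for the uniform measure on $(q_a,\omega,\theta_a,\theta_b)$ and on the states of the other particles.

\underline{Other pairs}. Any other pair contains a third particle, which is stationary and independent of its partner. Cut time into intervals of length $r/K$. In each interval, the two come within $r$ of each other with probability $O(r^2)$. The sum over intervals and pairs is $O(K^3Dr)$.

\underline{The same pair}. We discard the encounters for which one of the numbers $\dist(q_a,\partial Q)$, $|v_a\times v_b|$, $|v_a'\times v_b'|$ is less than $\eta$. By \eqref{newspeed}, their measure is at most $K^C\sqrt\eta$.

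Let $(v,v')$ stand for $(-v_a,-v_b)$ in the backward motion and for $(v_a',v_b')$ in the forward motion, and let $\theta,\theta'$ be the directions of these vectors. The lines through $q_a$ and $q_b$ with these directions meet at a point $p$. This point is within $CK^2r/\eta\le\varepsilon/3$ of both particles. Since $p-q_a$ depends only on the angles, $dp=dq_a$.

After a time $t$, the two particles are within $\varepsilon/3$ of $\gamma_{p,\theta}(|v|t)$ and $\gamma_{p,\theta'}(|v'|t)$ respectively. For $t\le\eta/(CK)$ they move apart along straight lines. Both speeds lie in $[\eta/(2K),2K]$. A new contact before time $D$ therefore implies
$$(p,\theta,\theta')\in Z_\varepsilon(|v|/|v'|).$$
In the backward motion the ratio is $s_a/s_b\notin\mathcal E$, so this event has measure $O(\varepsilon^{c_1/2})$.

In the forward motion, $(v,v')$ lies on the sphere $|v|^2+|v'|^2=s_a^2+s_b^2$. The uniform measure of this sphere has constant density in the coordinates $|v+v'|^2$, $\arg(v+v')$, $\arg(v-v')$. We have
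$$|v+v'|^2=s_a^2+s_b^2+2s_as_b\cos(\theta_a-\theta_b),$$
$$\arg(v-v')=\pi+2\arg\omega-\arg(v_a-v_b),$$
and $\arg(v+v')-\theta_a$ is a function of $\theta_a-\theta_b$. The map from $(\theta_a,\theta_b,\omega)$ to these coordinates is at most four-to-one, with Jacobian $4|v_a\times v_b|\ge4\eta$. So $(v,v')$ has density at most $CK^2/\eta\le L$ with respect to the uniform probability on the sphere. Under that probability, $(|v|/|v'|,\theta,\theta')$ has a bounded density. By Lemma \ref{cross}, a new contact has measure $O(L^{C_1+1}\varepsilon^{c_1})$. The claim is proved.

\underline{Conclusion}. By \eqref{flux}, the expected number of non-isolated encounters in $[0,D]$ is $O(K^3Dr^{1+c})=O(\vartheta)$. An isolated encounter in $[0,D]$ is a collision of the interacting system, and it is the only one in $[0,D]$. This bounds the first event in (ii). It also bounds the second, because $K^3r\ell=O(\vartheta)$.

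The integral over $q_a$ in \eqref{flux} equals $|Q|+O(r)$. Hence
$$\EE_{\nu_s}[\psi(s(\Delta))]=\psi(s)+r\Delta\,\LL\psi(s)+O(\vartheta).$$
The total jump rate of $S$ is $O(K^3)$, and (iii) follows.

It remains to see that $\LL$ makes critical jumps at rate $O(K^{-8})$. By \eqref{newspeed}, the angles for which $s_a'\le2\sigma$ have measure at most $C\sigma/\max(s_a,s_b)$. The corresponding total rate is $O(K^2\sigma)=O(K^{-8})$. If both new speeds exceed $2\sigma$, a critical jump puts in $\mathcal E^+$ a ratio involving $a$ or $b$. Each such ratio is a monotone function of $(s_a')^2$, with derivative at least $K^{-C}$ in absolute value. So $(s_a')^2$ lies in a set of measure at most $K^C|\mathcal E^+|$. By \eqref{newspeed} and \eqref{exc}, this happens at rate at most $K^C|\mathcal E^+|^{1/2}=O(K^{-8})$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{proofmain}
We take $w=e^{-K^2}$ and $\delta=w^{C_0}$. A {\bf random kick} adds independent increments to all the $q_a$ and all the $v_a$. Their common density is a fixed smooth radial density, rescaled so as to be supported in the disk of radius $\delta/(2K)$. A random kick has norm at most $\delta$.

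\begin{lem}\label{refresh}
Let $x$ be a state with speeds $s\in[\sigma,K]^N$ and with $\dist(q_a,\partial Q)>2\delta$ for all $a$. Apply a random kick, then the free flow for a time $\ell$, then an independent random kick. The law of the result is within $CK\delta$, in total variation, of a mixture of laws $\nu_{s'}$ with $|s'-s|\le2\delta$.
\end{lem}
\begin{proof}
The particles are independent, so consider one of them, with initial state $x_a$. Let $\chi$ be the density of its kick and $\Phi_0$ its free flow. At a point $y=(q',v')$ with $q'\in Q$ and $\dist(q',\partial Q)>2\delta$, the final density is
$$\int\chi(\xi-x_a)\,\chi(y-\Phi_0^\ell\xi)\,d\xi .$$
Fix the speed $u\ge\sigma/2$ of $\xi$. The remaining integral is a correlation for $\phi^{u\ell}$. The two functions are supported in the interior and have $C^2$ norms at most $\delta^{-C}$. By \eqref{BDL}, the final density is
$$|Q|^{-1}g(v')+O(\delta^{-C}e^{-c\sigma\ell}),$$
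where $g$ is a radial probability density supported in $\big||v'|-s_a\big|\le\delta/K$. Since $\sigma\ell\ge K^3$, the integral of the error is $O(\delta)$. The main term has mass $1-O(\delta)$ on the set of $y$ considered. Summing over the particles gives the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put $k_*=\lfloor K/(rD)\rfloor$ and $s^k=s(kD)$. We call $[kD,kD+\ell]$ the $k$-th gap and $[kD+\ell,(k+1)D]$ the $k$-th block. A quantity is negligible if it is $O(e^{-K/2})$.

By averaging, we can choose $\alpha\in[r^2,2r^2]$ such that
\begin{equation}\label{margin}
\PP\big(|\beta(s^k)-\alpha|\le e^{-K}\mbox{ for some }k\le k_*\big)\quad\mbox{is negligible.}
\end{equation}
Let $A_k^-$ be the event that $\beta(s^j)>\alpha$ for $j\le k$ and that gaps $0,\dots,k-1$ contain no collision. Let $A_k\subset A_k^-$ be the event that gap $k$ contains none either. The last condition of $(H_K)$, together with \eqref{exc} and Proposition \ref{block}(i), gives
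\begin{equation}\label{start}
1-\PP(A_0^-)=O(K^{-6}),\qquad\PP(A_0^-\setminus A_0)=O(K^4r\ell)=O(\vartheta).
\end{equation}

\underline{Comparison at the $k$-th gap}. Fix $k\le k_*$. Consider the orbit which receives independent random kicks at the times $kD$ and $kD+\ell$, and no other kick. It coincides with the true orbit before time $kD$, so we use the same notation $s^0,\dots,s^k$ and $A_k^-$ for both. Let $\tilde A_k\subset A_k^-$ be the event that the kicked orbit is defined and has no collision in gap $k$. We use two facts.

First, Corollary \ref{coupling} provides another coupling of the two orbits. Outside an event of negligible probability, they have the same collisions in every unit interval, and their speeds at integer times differ by at most $2w^3$. The function $\beta$ is $K^C$-Lipschitz on $[\sigma/2,2K]^N$. So, by \eqref{margin}, $A_k$ and $\tilde A_k$ agree in this coupling up to a negligible probability.

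Second, let $\xi$ be obtained from the state at time $kD$ by the first kick, the \emph{free} flow for a time $\ell$, and the second kick. On $\tilde A_k$, the kicked orbit starts block $k$ at $\xi$. The state at time $kD$ is regular up to a negligible probability, so Lemma \ref{refresh} applies on $A_k^-$. Conditionally on the past, and up to a negligible error, the law of $\xi$ is a mixture of laws $\nu_{s'}$ with $|s'-s^k|\le2\delta$. All these $s'$ are admissible.

\underline{Control of the events $A_k$}. On $A_k\setminus A_{k+1}$, there is a collision in gap $k+1$, or there are two collisions in block $k$, or a single collision in block $k$ brings a term of $\beta$ down to $\alpha$ or below. In the last case, the corresponding collision of the coupled kicked orbit is critical. The two facts and Proposition \ref{block} therefore give
\begin{equation}\label{loss}
\PP(A_k\setminus A_{k+1})=O(\vartheta)\quad(k<k_*),
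\end{equation}
\begin{equation}\label{one}
\PP(A_k\cap\{\mbox{a collision in block }k\})=O(K^3rD)\quad(k\le k_*).
\end{equation}
Since $k_*\vartheta\le K^{-7}$, we get $1-\PP(A_{k_*})=O(K^{-6})$. Moreover, \eqref{start} and \eqref{loss} show that $\PP(A_k^-\setminus A_k)=O(\vartheta)$ for every $k\le k_*$. By the first fact, the same bound holds for $A_k^-\setminus\tilde A_k$.

\underline{Telescoping}. Round each $t_j$ down to a multiple of $rD$. By \eqref{one} and the bound $O(K^3)$ on the jump rate of $S$, this changes the two expectations in the theorem by $O(K^{-6}+K^4rD)$. We may thus regard $\varphi$ as a function of $(s^0,\dots,s^{k_*})$.

Let $U_k(s^0,\dots,s^k)$ be the expectation of $\varphi$ when the sequence is continued with the Markov kernel $e^{rD\LL}$. Then $|U_k|\le1$, and $U_k$ is $CK^3$-Lipschitz by Lemma \ref{lip}. With $\psi=U_{k+1}(s^0,\dots,s^k,\cdot)$, we have $U_k=e^{rD\LL}\psi(s^k)$. The function $e^{rD\LL}\psi$ is $CK^3$-Lipschitz too.

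We pass to the kicked orbit by the first fact, and then replace $\tilde A_k$ by $A_k^-$. This gives
$$\EE[\mathbf 1_{A_k}(U_{k+1}-U_k)]
=\EE\Big[\mathbf 1_{A_k^-}\big(\psi(s(\Phi^\Delta\xi))-e^{rD\LL}\psi(s^k)\big)\Big]+O(\vartheta),$$
where $s(x)$ denotes the speeds of the state $x$. By the second fact and Proposition \ref{block}(iii), the right side is $O(\vartheta)$.

The events $A_k$ decrease. So the sum $\sum_{k<k_*}\mathbf 1_{A_k}(U_{k+1}-U_k)$ is bounded by $2$ in absolute value, and it equals $\varphi-U_0$ on $A_{k_*}$. Hence
$$|\EE[\varphi]-\EE[U_0]|\le Ck_*\vartheta+4(1-\PP(A_{k_*}))=O(K^{-6}).$$
As $\EE[U_0]$ is the expectation of $\varphi$ for the process $S$, the total error is at most $1/K=r^\kappa$ for small $r$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{fixed}]
For a fixed smooth compactly supported density, the conditioned law satisfies $(H_K)$ when $r$ is small. It converges in total variation to the unconditioned law. So Theorem \ref{main} gives the result in this case. Such densities are dense in $L^1$, and neither evolution increases the total variation distance.
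\end{proof}

\section{Proof of Theorem \ref{fourier}}\label{proofheat}
Constants may now depend on $\Theta_0$ and on $t$. Let $\theta_-$ and $\theta_+$ be the minimum and the maximum of $\Theta_0$. The solution of \eqref{heat} is smooth and takes its values in $[\theta_-,\theta_+]$. Put $t_*=M^2t/(n\lambda)$.

We use the following theorem of Sasada \cite{Sasada}. Consider \eqref{gen} for a chain of $n$ particles, that is $\lambda_{ab}=\mathbf 1_{\{|a-b|=1\}}$, with energies uniformly distributed on the simplex of total energy $nE$. Then the spectral gap is at least $c\sqrt E\,n^{-2}$.

\underline{Reduction to the Markov process}. We have $K=r^{-\kappa}\ge\lambda^{-2}$. So $N=nM\le K^{1/10}$, and $t_*\le K$ for large $M$. Multiply the initial density by a $1$-Lipschitz radial cutoff, equal to $1$ for $|v|\le K-1$ and to $0$ for $|v|\ge K$, and normalize. This changes the law by $o(1)$, and $(H_K)$ then holds. The function
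$$\varphi(s)=\min\Big(1,\ \max_i\big|\sqrt{E_i}-\sqrt{\Theta(t,i/M)}\big|\Big)$$
is $1$-Lipschitz. By Theorem \ref{main}, it is enough to prove the assertion for $S$ at time $t_*$, started from the Gaussian speeds.

\underline{The currents}. Write $p_a=\langle v_a,\omega\rangle$. In a collision with $b$, particle $a$ gains the energy $(p_b^2-p_a^2)/2$. Hence
$$\LL E_i=\frac{n\lambda}{|Q|}\sum_{j=i\pm1}I_{ij},\qquad
I_{ij}=\frac1{n^2}\sum_{a\in i,\,b\in j}\int(p_a-p_b)_+\frac{p_b^2-p_a^2}2\,
d\omega\,\frac{d\theta_a\,d\theta_b}{(2\pi)^2}.$$
The bracket of the martingale part of $E_i$ grows at rate at most $C\lambda(B_{i-1}+B_i+B_{i+1})$, where $B_i=\frac1n\sum_{a\in i}s_a^5$.

Let $\Pi$ be the reversible law with exponential energies of mean $\theta_+$. Let $\mathcal R$ be the set where all the $E_i$ lie in $[\theta_-/2,2\theta_+]$. Under $\Pi$, given $E=(E_i)$ and with uniform directions, the velocities of layer $i$ are uniform on the sphere of radius $\sqrt{2nE_i}$ in $\RR^{2n}$, independently for different layers. One coordinate can be written $\sqrt{2nE_i}\,G_1/|G|$ with $G$ standard Gaussian. On $\mathcal R$, it is within $Cn^{-1/2}$ of $\sqrt{E_i}\,G_1$ in $L^3$.

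If $p_a,p_b$ are independent centred Gaussians with variances $E_i,E_j$, then
$$\EE[p_a+p_b\mid p_a-p_b]=\frac{E_i-E_j}{E_i+E_j}(p_a-p_b),$$
and $\EE[(p_a-p_b)_+^3]=\sqrt{2/\pi}\,(E_i+E_j)^{3/2}$. We conclude that, on $\mathcal R$,
\begin{equation}\label{micro}
\Pi[I_{ij}\mid E]=\sqrt{2\pi}\,\mathrm j(E_i,E_j)+O(n^{-1/2}),\qquad\Pi[B_i\mid E]\le C,
\end{equation}
where $\mathrm j(x,y)=(y-x)\sqrt{x+y}$.

\underline{Averaging}. Let $\Xi=\mathbf 1_{\mathcal R}(F-\Pi[F\mid E])$, where $F$ is one of the functions $I_{i,i\pm1}$ or $B_i$. Then $|\Xi|\le\Lambda:=Cn^{3/2}$.

The Dirichlet form $\mathcal D$ of $\LL$ dominates the sum of the forms of $M$ chains, one in each layer. By Sasada's theorem and tensorization, this sum has a spectral gap at least $g:=cn^{-2}$ on every level set of $E$ in $\mathcal R$. On such a level set $\Xi$ is centred, so
$$|\Pi[\Xi f^2\mid E]|\le2\Lambda\,\Pi[f^2\mid E]^{1/2}\var(f\mid E)^{1/2}.$$
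It follows that $a\Pi[\Xi f^2]-\mathcal D(f)\le a^2\Lambda^2/g$ whenever $a\in\RR$ and $\Pi[f^2]=1$. The Feynman--Kac bound for reversible processes \cite[Appendix 1]{KL} then gives
$$\EE_\Pi\Big[\exp\Big(a\int_0^u\Xi(S_{u'})\,du'\Big)\Big]\le e^{ua^2\Lambda^2/g}.$$
For each $u\le t_*$, we deduce that
$$\PP_\Pi\Big(\Big|\int_0^u\Xi(S_{u'})\,du'\Big|>M^{-7}t_*\Big)
\le2\exp\Big(-\frac{gM^{-14}t_*}{4\Lambda^2}\Big)\le2e^{-cn^3}.$$

Our initial law has density at most $(\theta_+/\theta_-)^N\le e^{Cn^2}$ with respect to $\Pi$. Take a union bound over the $3M$ functions $F$ and over $O(\Lambda M^7)$ equally spaced values of $u$. With probability tending to $1$, all these integrals are bounded by $2M^{-7}t_*$ for all $u\le t_*$.

On this event, and until the exit from $\mathcal R$, the brackets are at most $C\lambda t_*\le CM^2/n$. By Doob's inequality, the probability that one of the stopped martingales exceeds $M^{-5}$ in absolute value is $o(1)+O(M^{13}/n)=o(1)$. By Chebyshev's inequality, the same is true of the initial deviations $E_i(0)-\Theta_0(i/M)$.

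Now measure time in units of $M^2/(n\lambda)$ and use \eqref{micro}. With probability tending to $1$, for all $u\le t$ up to and including the exit time from $\mathcal R$,
$$E_i(u)=\Theta_0(i/M)+\int_0^u\mathcal F_i(E(u'))\,du'+R_i(u),\qquad|R_i(u)|\le CM^{-5},$$
where
$$\mathcal F_i(E)=\frac{\sqrt{2\pi}\,M^2}{|Q|}\sum_{j=i\pm1}\mathrm j(E_i,E_j).$$

\underline{The discrete heat equation}. Put $Y=E-R$ and $\Theta_i(u)=\Theta(u,i/M)$. The map $\mathcal F$ is $CM^2$-Lipschitz near $\mathcal R$ for the maximum norm. Together with Taylor's formula and \eqref{heat}, this gives
$$Y_i'=\mathcal F_i(Y)+O(M^{-3}),\qquad\Theta_i'=\mathcal F_i((\Theta_j)_j)+O(M^{-2}).$$
The function $\mathrm j$ is antisymmetric, and $\partial_y\mathrm j=(x+3y)/(2\sqrt{x+y})>0$. Grouping the two terms attached to each pair of adjacent layers, we obtain
$$\sum_i\operatorname{sgn}(Y_i-\Theta_i)\big(\mathcal F_i(Y)-\mathcal F_i((\Theta_j)_j)\big)\le0 .$$
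Therefore $\sum_i|Y_i-\Theta_i|\le C/M$, and so $\max_i|E_i-\Theta_i|\le C/M$, up to and including the exit time. For large $M$ this is incompatible with an exit from $\mathcal R$. The bound thus holds at time $t$, and Theorem \ref{fourier} is proved.\qed

\begin{thebibliography}{99}
\bibitem{BDL} V. Baladi, M. Demers, C. Liverani, Exponential decay of correlations for finite horizon Sinai billiard flows, Invent. Math. 211 (2018).
\bibitem{BGNST} P. B\'alint, T. Gilbert, P. N\'andori, D. Sz\'asz, I. P. T\'oth, On the limiting Markov process of energy exchanges in a rarely interacting ball-piston gas, J. Stat. Phys. 166 (2017).
\bibitem{BGST} P. B\'alint, T. Gilbert, D. Sz\'asz, I. P. T\'oth, What mathematical billiards teach us about statistical physics?, arXiv:2009.06284.
\bibitem{BNST} P. B\'alint, P. N\'andori, D. Sz\'asz, I. P. T\'oth, Equidistribution for standard pairs in planar dispersing billiard flows, Ann. Henri Poincar\'e 19 (2018).
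\bibitem{BGS} T. Bodineau, I. Gallagher, L. Saint-Raymond, From hard sphere dynamics to the Stokes--Fourier equations, Ann. PDE 3 (2017).
\bibitem{BS} L. Bunimovich, Ya. Sinai, Statistical properties of Lorentz gas with periodic configuration of scatterers, Comm. Math. Phys. 78 (1981).
\bibitem{CLO} G. Canestrari, C. Liverani, S. Olla, Heat equation from a deterministic dynamics, arXiv:2310.13338.
\bibitem{DHM} Y. Deng, Z. Hani, X. Ma, Hilbert's sixth problem: derivation of fluid equations via Boltzmann's kinetic theory, arXiv:2503.01800.
\bibitem{DL} D. Dolgopyat, C. Liverani, Energy transfer in a fast-slow Hamiltonian system, Comm. Math. Phys. 308 (2011).
\bibitem{GG} P. Gaspard, T. Gilbert, Heat conduction and Fourier's law by consecutive local mixing and thermalization, Phys. Rev. Lett. 101 (2008), 020601.
\bibitem{GKS} A. Grigo, K. Khanin, D. Sz\'asz, Mixing rates of particle systems with energy exchange, Nonlinearity 25 (2012).
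\bibitem{Kac} M. Kac, Foundations of kinetic theory, Proc. Third Berkeley Symposium, vol. III, 1956.
\bibitem{Kifer} Y. Kifer, Random perturbations of dynamical systems, Birkh\"auser, 1988.
\bibitem{KL} C. Kipnis, C. Landim, Scaling limits of interacting particle systems, Springer, 1999.
\bibitem{Pene} F. P\`ene, Self-intersections of trajectories of Lorentz process, arXiv:1304.0884.
\bibitem{PS} F. P\`ene, B. Saussol, Spatio-temporal Poisson processes for visits to small sets, Israel J. Math. 240 (2020).
\bibitem{Ph} M. Phalempin, Limit theorems for self-intersecting trajectories in $\mathbb Z$-extensions, arXiv:2201.01980.
\bibitem{Sasada} M. Sasada, Spectral gap for stochastic energy exchange model with nonuniformly positive rate function, Ann. Probab. 43 (2015).
\bibitem{Sinai} Ya. Sinai, Dynamical systems with elastic reflections, Russian Math. Surveys 25 (1970).
\bibitem{SC} Ya. Sinai, N. Chernov, Ergodic properties of certain systems of two-dimensional discs and three-dimensional balls, Russian Math. Surveys 42 (1987).
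\end{thebibliography}

\end{document}
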